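\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\qed}{\hfill \rule{.5em}{1em}}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\II}{{\cal I}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{The Genus of Rigid Projective Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

The subject of this paper is the dimension of the Hilbert scheme of smooth
curves in projective space. We treat curves whose genus is large compared
with their degree. For such curves the standard estimate from deformation
theory gives no information.

Let $C\subset\PP^r$ be a smooth irreducible nondegenerate complex curve of
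degree $d$ and genus $g$. Every component $Z$ of the Hilbert scheme through
$[C]$ satisfies
$$
\dim Z\ \geq\ \chi(N_C)\ =\ (r+1)d-(r-3)(g-1).
$$
For $r\geq4$ the right side is often negative, so this does not exclude that
$C$ is {\bf rigid}, that is, that it moves only by projective
transformations. Harris and Morrison \cite[1.47]{HM} expected rational
normal curves to be the only rigid curves. Keem, Kim and Lopez \cite{KKL}
confirmed this for $r=3$, and in a restricted range of $d$ and $g$ for
$r\geq4$. D.~Chen \cite{Chen} studied the case of large genus by deforming
$C$ on a surface of small degree. He improved the estimate above for $r=3$
and $g^2\geq d^3$, and proved that no curve in $\PP^4$ with
$g>3d^{3/2}+O(d)$ is rigid. He conjectured \cite[Conjecture 1.6]{Chen} that
for every $r\geq5$ there is a constant $\lambda$, depending on $r$, such
that no curve with
\begin{equation}
\label{chen}
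g\ \geq\ \lambda\, d^{3/2}+O(d)
\end{equation}
is rigid.

We prove this conjecture, with a bound of the best possible order in both
$d$ and $r$. For $r\geq4$ put
$$
\lambda_r=\min\left\{1,\ \frac{6}{\sqrt{r-2}}\right\}.
$$
Theorem \ref{main} gives a constant $c_r$ such that every component $Z$ as
above satisfies
\begin{equation}
\label{bound}
\dim Z\ \geq\ g-\lambda_r\,d^{3/2}-c_r\,d^{4/3}.
\end{equation}
Hence the conjecture holds with any $\lambda>\lambda_r$, and in $\PP^4$
Chen's constant $3$ can be replaced by any number larger than $1$. Together
with an elementary upper bound, (\ref{bound}) shows that
$\dim Z=g+O_r(d^{3/2})$ for every component.

Section three shows that the bound is sharp. For $r=49n^3$, with $n$
sufficiently large, theorem \ref{sharp} produces rigid curves in $\PP^r$ of
arbitrarily large degree with
\begin{equation}
\label{exact}
g\ =\ \frac{2}{3\sqrt{3r}}\;d^{3/2}-\frac27 .
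\end{equation}
So neither the exponent $3/2$ nor the order $r^{-1/2}$ of the constant can
be improved in general. These curves also contradict the expectation of
\cite{HM}, if rigidity is understood as in definition \ref{rigid}. They come
from isolated fixed points of a cyclic group acting on the Hilbert scheme of
an abelian threefold.

\section{Equations of a Curve}

We work over ${\bf C}$. A {\bf curve} is always smooth, irreducible and
projective, except when it is the base of a family. In the first two
sections $r\geq4$, and $C\subset\PP^r$ is a nondegenerate curve of degree
$d$ and genus $g$. In particular $d\geq4$. We write $\partial_i$ for
$\partial/\partial x_i$.

\begin{definition}
\label{rigid}
A nondegenerate curve $C\subset\PP^r$ is {\bf rigid} if the orbit of $[C]$
under $\PGL_{r+1}$ is an open subset of $\Hilb(\PP^r)$.
\end{definition}

The Hilbert scheme then has dimension at most $r^2+2r$ at $[C]$. We do not
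require it to be reduced there. An infinitesimally rigid curve is rigid in
this sense, so our bounds on the genus apply to it too.

We use the following estimate, which is a case of
\cite[Proposition 2.6]{Chen} and rests on \cite[I.2.13 and I.2.15]{Kol}.

\begin{proposition}
\label{ci}
Let $X\subset\PP^r$ be a surface which is a complete intersection of
hypersurfaces of degrees $e_1,\ldots,e_{r-2}$. Suppose that $X$ contains $C$
and is smooth at the general point of $C$. Then
$$
\dim_{[C]}\Hilb(X)\ \geq\ g-1+\Bigl(r+1-\sum e_i\Bigr)d .
$$
\end{proposition}

What matters in this estimate is the sum of the $e_i$, and the degree of $X$
may be large. We shall therefore take the equations from projections of $C$
to spaces of different dimensions. For related results on equations of small
degree see \cite{CP} and \cite{Wal}.

\begin{lemma}
\label{count}
A curve $D$ of degree $d$ in $\PP^j$, $j\geq3$, lies on a hypersurface of
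degree at most $(j!\,d)^{1/(j-1)}$.
\end{lemma}
{\bf Proof:}
Let $k$ be the integer part of $(j!\,d)^{1/(j-1)}$. Then
$$
\binom{k+j}{j}>\frac{(k+1)^j}{j!}>(k+1)d\geq kd+1\geq h^0(\OO_D(k)).
$$
\qed

Let $x_0,\ldots,x_r$ be homogeneous coordinates. For $3\leq j\leq r$
consider the least degree of a nonzero form in $x_0,\ldots,x_j$ vanishing on
$C$. As the coordinates vary, this degree takes a constant value $s_j$ on a
dense open set. Call a coordinate system {\bf general} if, for each such
$j$, it gives the value $s_j$ and $(x_0:\cdots:x_j)$ embeds $C$ in $\PP^j$.
We have $s_3\geq s_4\geq\cdots\geq s_r$, and lemma \ref{count} gives
\begin{equation}
\label{small}
s_4+\cdots+s_r\ \leq\ (r-3)(24d)^{1/3}.
\end{equation}

\begin{lemma}
\label{triangle}
There are a general coordinate system and forms
$f_j\in{\bf C}[x_0,\ldots,x_j]$, $3\leq j\leq r$, such that $f_j$ has degree
$s_j$, vanishes on $C$, and contains $x_j^{s_j}$ with coefficient one. The
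form $\partial_jf_j$ does not vanish identically on $C$.
\end{lemma}
{\bf Proof:}
Start with a general system and treat $j=r,r-1,\ldots,3$ in this order.
Choose a nonzero form $f_j$ of degree $s_j$ in $x_0,\ldots,x_j$ vanishing on
$C$. Replace $x_i$ by $x_i-a_ix_j$ for $i<j$. For general $a_i$ the new
system is still general, and the coefficient of $x_j^{s_j}$ becomes
$f_j(a_0,\ldots,a_{j-1},1)\neq0$. Divide $f_j$ by this number. The forms
$f_l$ with $l>j$ keep their properties under this change. Finally,
$\partial_jf_j$ is a nonzero form of degree $s_j-1$ in $x_0,\ldots,x_j$, so
it cannot vanish on $C$.
\qed

We fix these coordinates and forms. Call a form
$h\in{\bf C}[x_0,\ldots,x_4]$ {\bf transversal} if it vanishes on $C$ and
the gradients of $h$ and $f_4$ are independent at the general point of $C$.
For example, $f_3$ is transversal, because the minor belonging to $x_3,x_4$
is $\partial_3f_3\cdot\partial_4f_4$.

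\begin{proposition}
\label{reduction}
If there is a transversal form of degree $t$, then
$$
\dim_{[C]}\Hilb(\PP^r)\ \geq\ g-1+(r+1-t-s_4-\cdots-s_r)\,d .
$$
\end{proposition}
{\bf Proof:}
Let $h$ be such a form. The form $f_4$ is irreducible, since it has least
degree in a prime ideal. It does not divide $h$, by transversality. So
$h=f_4=0$ is a surface in $\PP^4$. Let $X\subset\PP^r$ be defined by
$h,f_4,\ldots,f_r$. Each $f_j$ is monic in $x_j$, so $X$ is finite over that
surface, and is therefore a complete intersection. Its Jacobian matrix is
block triangular. By lemma \ref{triangle} it has rank $r-2$ at the general
point of $C$. Now apply proposition \ref{ci}.
\qed

\section{Curves of Large Genus}

By (\ref{small}) and proposition \ref{reduction}, it remains to find one
transversal form of small degree. The form $f_3$ will give the constant $1$.
The next two lemmas will give the constant $6/\sqrt{r-2}$.

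\begin{lemma}
\label{second}
Let $k$ be an integer such that
$$
k\ \geq\ 6\sqrt{d/s_4}+(36d)^{1/3}\qquad\mbox{and}\qquad kd\leq2g-2 .
$$
Then there is a transversal form of degree at most $k$.
\end{lemma}
{\bf Proof:}
Put $s=s_4$ and $S={\bf C}[x_0,\ldots,x_4]$. Let $I\subset S$ be the ideal
of the image of $C$ in $\PP^4$. It is a prime of height three. Suppose that
the lemma is false. Then every form $h\in I$ of degree at most $k$ satisfies
$$
\partial_ih\,\partial_4f_4-\partial_4h\,\partial_if_4\in I
\qquad\mbox{for all } i .
$$
Since $\partial_4f_4\notin I$, we get for forms of degree at most $k$
\begin{equation}
\label{step}
h\in I\ \mbox{ and }\ \partial_4h\in I\quad\Longrightarrow\quad
\partial_ih\in I\ \mbox{ for all } i .
\end{equation}

We claim that if $\deg h\leq k$ and $\partial_4^ah\in I$ for $0\leq a<j$,
then all derivatives of $h$ of order less than $j$ lie in $I$. This is clear
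for $j=1$. For $j>1$ apply (\ref{step}) to $\partial_4^ah$ with $a<j-1$. It
gives $\partial_4^a(\partial_ih)\in I$ for these $a$. So the case $j-1$
applies to each $\partial_ih$, and the claim follows.

Let $I^{(j)}$ be the ideal of polynomials whose derivatives of order less
than $j$ all lie in $I$. This is the $j$-th symbolic power of $I$. Since $I$
has height three, the theorem of Ein, Lazarsfeld and Smith
\cite[Theorem A]{ELS} gives $I^{(3e)}\subset I^e$ for all $e\geq1$. Take
$e=\lfloor k/s\rfloor+1$. Then $es>k$, so $I^e$ contains no nonzero form of
degree $k$. By the claim, the linear map
$$
S_k\longrightarrow\bigoplus_{a=0}^{3e-1}(S/I)_{k-a},\qquad
h\longmapsto(\partial_4^ah)_a ,
$$
is injective.

As $kd\leq2g-2$, Clifford's theorem bounds the dimension of each summand by
$kd/2+1\leq(k+1)d/2$. Thus $\binom{k+4}{4}\leq3e(k+1)d/2$, and so
$$
k^3<(k+2)(k+3)(k+4)\leq36\,de\leq\frac{36d}{s}\,k+36d .
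$$
Write $u=6\sqrt{d/s}$ and $v=(36d)^{1/3}$. We have shown that
$k^3<ku^2+v^3$. But $k\geq u+v$ gives $k^3\geq ku^2+kv^2\geq ku^2+v^3$, a
contradiction.
\qed

\begin{lemma}
\label{dichotomy}
Either $s_4\geq r-2$ or $s_3\leq r^r$.
\end{lemma}
{\bf Proof:}
Suppose that $s_4<r-2$. The forms $f_4,\ldots,f_r$ define a complete
intersection threefold. Let $V$ be an irreducible component of it which
contains $C$, with the reduced structure. B\'ezout's theorem gives
$\deg V\leq s_4^{r-3}$. Since $V$ is nondegenerate, $\deg V\geq r-2$.

A general projection to $\PP^4$ maps $V$ birationally onto an irreducible
hypersurface of degree $\deg V>s_4$. It also maps $C$ into a hypersurface of
degree $s_4$. The two hypersurfaces meet in a surface of degree at most
$s_4^{r-2}$, which contains the image of $C$. Projecting once more, we find
$s_3\leq s_4^{r-2}\leq r^r$.
\qed

\begin{theorem}
\label{main}
Let $r\geq4$ and $\lambda_r=\min\{1,6/\sqrt{r-2}\}$. There is a constant
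$c_r$ such that every irreducible component $Z$ of $\Hilb(\PP^r)$ containing
a nondegenerate curve of degree $d$ and genus $g$ satisfies
$$
g-\lambda_rd^{3/2}-c_rd^{4/3}\ \leq\ \dim Z\ \leq\ g+(r+1)d+r-3 .
$$
In particular Chen's conjecture holds, with any $\lambda>\lambda_r$ in
{\rm (\ref{chen})}.
\end{theorem}
{\bf Proof:}
Take $[C]$ general in $Z$. Then $C$ is a nondegenerate curve and
$\dim Z=\dim_{[C]}\Hilb(\PP^r)$. By (\ref{small}) and proposition
\ref{reduction}, a transversal form of degree $t$ gives
\begin{equation}
\label{use}
\dim Z\ \geq\ g-td-3(r-3)d^{4/3}.
\end{equation}

We first prove the lower bound with the constant $1$. We may assume
$g\geq d^{3/2}$. Halphen's bound, proved by Gruson and Peskine \cite{GP},
says that a curve of degree $d>s(s-1)$ in $\PP^3$ which lies on no surface
of degree less than $s$ has genus at most $1+\frac d2(s+\frac ds-4)$. For
$s=\lfloor\sqrt d\rfloor$ we have $s+d/s<2\sqrt d+1$, so this bound is less
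than $d^{3/2}$. Hence $s_3<\sqrt d$, and we apply (\ref{use}) to $f_3$.

We now prove it with the constant $6/\sqrt{r-2}$. If $s_3\leq r^r$, apply
(\ref{use}) to $f_3$ again. Otherwise $s_4\geq r-2$, by lemma
\ref{dichotomy}. Put
$$
k=\left\lceil 6\sqrt{d/(r-2)}+(36d)^{1/3}\right\rceil .
$$
If $kd>2g-2$, then $g\leq kd$, and the asserted lower bound is negative once
$c_r\geq5$. If $kd\leq2g-2$, lemma \ref{second} allows us to apply
(\ref{use}) with $t\leq k$.

The upper bound is standard. A general projection to $\PP^2$ is an immersion
on $C$, and gives an exact sequence
$$
0\longrightarrow\OO_C(1)^{r-2}\longrightarrow N_C\longrightarrow K_C(3)
\longrightarrow0 .
$$
Hence $\dim Z\leq h^0(N_C)\leq(r-2)(d+1)+3d+g-1$.

Finally, a rigid curve satisfies
$g\leq\lambda_rd^{3/2}+c_rd^{4/3}+r^2+2r$. For $\lambda>\lambda_r$ the right
side is less than $\lambda d^{3/2}$ plus a constant depending on $r$ and
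$\lambda$.
\qed

\section{Rigid Curves of Large Genus}

We now construct the curves in (\ref{exact}). Let $Y$ be the hyperelliptic
curve $y^2=x^7+1$, of genus three. Let $\zeta=e^{2\pi i/7}$, and let $G$ be
the group of order seven generated by $\sigma(x,y)=(\zeta x,y)$. It fixes
exactly three points of $Y$, namely $(0,\pm1)$ and $\infty$. Embed $Y$
equivariantly in its Jacobian $A$ by $p\mapsto[p-\infty]$. Restriction
identifies $\hat A=\Pic^0(A)$ with $\Pic^0(Y)$.

We say that a vector has weight $w\in{\bf Z}/7$ if $\sigma^*$ multiplies it
by $\zeta^w$. The differentials $x^{j-1}dx/y$, $j=1,2,3$, have weights
$1,2,3$. So $H^0(T_A)$ and $H^1(\OO_A)$ both have weights $-1,-2,-3$. It
follows that
\begin{equation}
\label{weights}
H^0(T_A)^G=H^1(T_A)^G=0,\qquad H^p(\OO_A)^G=0\quad\mbox{for }p>0 .
\end{equation}
The fixed subgroup $A^G$ has order $\prod_{j=1}^6(1-\zeta^j)=7$, and $G$
acts freely on $A^\circ=A\setminus A^G$.

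The threefold $A$ is simple. Indeed, it has complex multiplication by
${\bf Q}(\zeta)$, of type $\{1,2,3\}$. The only proper CM subfield is
${\bf Q}(\sqrt{-7})$, and the types induced from it are $\{1,2,4\}$ and
$\{3,5,6\}$. So the type of $A$ is primitive, which implies that $A$ is
simple \cite[\S8]{Shi}.

Write $[m]$ for multiplication by $m\geq1$, and put $Y_m=[m]^{-1}(Y)$. For a
vector bundle $E$ on $Y$, the decomposition into characters of $A[m]$ is
\begin{equation}
\label{characters}
H^0(Y_m,[m]^*E)=\bigoplus_{\alpha\in\hat A[m]}H^0(Y,E\otimes\alpha).
\end{equation}
Taking $E=\OO_Y$ shows that $Y_m$ is connected. Thus $Y_m$ is a
$G$-invariant curve, \'etale of degree $m^6$ over $Y$. Its genus is
$2m^6+1$.

\begin{lemma}
\label{isolated}
There is an integer $m_0\geq1$ such that, for $m$ prime to $m_0$,
$$
h^0(N_{Y_m/A})=4\qquad\mbox{and}\qquad H^0(N_{Y_m/A})^G=0 .
$$
For these $m$, the point $[Y_m]$ is isolated in the fixed locus
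$\Hilb(A)^G$.
\end{lemma}
{\bf Proof:}
Put $N=N_{Y/A}$. Its dual is the kernel of $H^0(K_Y)\otimes\OO_Y\to K_Y$.
This map is the pullback, under $x:Y\to\PP^1$, of the evaluation map of
$\OO_{\PP^1}(2)$, whose kernel is $\OO_{\PP^1}(-1)^{\oplus2}$. Hence
$N\cong H^{\oplus2}$ with $H=\OO_Y(2\infty)$, and $h^0(N)=4$.

The $\alpha\in\hat A$ with $H^0(H\otimes\alpha)\neq0$ form a theta divisor.
By Raynaud's theorem \cite{Ray}, the closure of its set of torsion points is
a finite union of translates of abelian subvarieties. Since $\hat A$ is
simple, this set is finite. Let $m_0$ be the product of the orders of its
elements. We have $N_{Y_m/A}=[m]^*N$. For $m$ prime to $m_0$, formula
(\ref{characters}) shows that pullback gives an isomorphism
$H^0(N)\cong H^0(N_{Y_m/A})$, and this isomorphism is equivariant.

Now consider the exact sequence
$$
H^0(T_A|_Y)^G\longrightarrow H^0(N)^G\longrightarrow H^1(T_Y)^G .
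$$
The first term is $H^0(T_A)^G=0$. The dual of $H^1(T_Y)$ has the basis
$(dx)^2/y$ and $x^j(dx)^2/y^2$, $0\leq j\leq4$. The weights are
$2,2,3,4,5,6$, so the last term vanishes as well. Therefore
$H^0(N_{Y_m/A})^G=0$. This is the tangent space of $\Hilb(A)^G$ at $[Y_m]$.
\qed

The proof of the next lemma follows Hacon's approach to generic vanishing
\cite{Hac}.

\begin{lemma}
\label{sections}
Let $M$ be an ample symmetric line bundle on $A$. For all sufficiently large
$m$ the restriction map $H^0(A,M)\to H^0(Y_m,M)$ is bijective.
\end{lemma}
{\bf Proof:}
We first note that $H^i(\II_Y\otimes\alpha)=0$ for $i\leq1$ and all
$\alpha\in\hat A$. If $\alpha$ is nontrivial, this holds because
$H^*(A,\alpha)=0$ and $H^0(Y,\alpha)=0$. If $\alpha$ is trivial, it holds
because $H^i(\OO_A)\to H^i(\OO_Y)$ is bijective for $i\leq1$.

Let $\cal P$ be the Poincar\'e bundle on $A\times\hat A$, and let $p_1,p_2$
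be the projections. The perfect complex
$K=Rp_{2*}(p_1^*\II_Y\otimes{\cal P})$ has derived fibers
$R\Gamma(\II_Y\otimes\alpha)$, with cohomology in degrees two and three
only. As $\hat A$ is projective, $K$ is represented by a complex of vector
bundles $K^2\to K^3$.

Put $\Phi(F)=Rp_{1*}(p_2^*F\otimes{\cal P})$, and let $\hat M$ be the vector
bundle $p_{2*}(p_1^*M\otimes{\cal P})$. Let $\varphi_M:A\to\hat A$ be the
isogeny defined by $M$. Mukai \cite[2.2, 3.4, 3.11]{Muk} proves that
$$
\Phi(\hat M)\cong M[-3],\qquad
\Phi\circ[m]^*\cong[m]_*\circ\Phi,\qquad
\varphi_M^*\hat M\cong(M^{-1})^{\oplus h^0(M)} .
$$
Here $M[-3]$ is the shifted complex, and the first formula uses the symmetry
of $M$. Set $F_m=[m]^*\hat M$. The projection formula gives
$$
H^i(A,\II_{Y_m}\otimes M)=H^i(A,\II_Y\otimes[m]_*M)
={\bf H}^{i+3}(\hat A,K\otimes F_m).
$$
The bundle $\varphi_M^*F_m$ is a sum of copies of $M^{-m^2}$. So
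$H^j(K^l\otimes F_m)$ is a direct summand of a sum of copies of
$H^j(A,\varphi_M^*K^l\otimes M^{-m^2})$. By Serre duality and Serre
vanishing, this is zero for $j<3$ and $m$ large. The hypercohomology of
$K\otimes F_m$ then vanishes in degrees less than five. Hence
$H^i(\II_{Y_m}\otimes M)=0$ for $i\leq1$.
\qed

Let $q:A\to W=A/G$ be the quotient map, and put $W^\circ=A^\circ/G$. The
theta divisor $\Theta=Y+Y$ is symmetric and $G$-invariant. The group acts
trivially on the fibers of $\OO_A(7\Theta)$ over $A^G$, so this bundle
descends to an ample line bundle $L$ on $W$. Fix $n$ such that $L^n$ is very
ample. Embed $W$ in $\PP^r$ by the complete linear system $|L^n|$.

To compute $r$ we average traces on $H^0(\OO_A(7n\Theta))$. The identity has
trace $(7n)^3$. By the holomorphic Lefschetz formula, the trace of any other
element of $G$ equals its alternating trace on $H^*(\OO_A)$. Using
$\chi(\OO_A)=0$ and (\ref{weights}), we obtain
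\begin{equation}
\label{r}
r+1=\frac{(7n)^3}{7}+\sum_p(-1)^p\dim H^p(\OO_A)^G=49n^3+1 .
\end{equation}

\begin{lemma}
\label{threefold}
The natural map $H^0(T_{\PP^r})\to\Hom(\II_W,\OO_W)$ is surjective.
\end{lemma}
{\bf Proof:}
Removing finitely many points from a smooth threefold does not change $H^0$
or $H^1$ of a vector bundle. Also, $q$ is \'etale over $W^\circ$. So
(\ref{weights}) gives
$$
H^1(W^\circ,T_{W^\circ})=H^1(W^\circ,\OO)=0,
$$
and we have $H^0(W^\circ,\OO(1))=H^0(\PP^r,\OO(1))$. By the Euler sequence
and the normal sequence, both of the maps
$$
H^0(T_{\PP^r})\longrightarrow H^0(T_{\PP^r}|_{W^\circ})
\longrightarrow H^0(N_{W^\circ/\PP^r})
$$
are surjective. The lemma follows, since a homomorphism $\II_W\to\OO_W$ is
determined by its restriction to $W^\circ$.
\qed

The first step of the next proof shows that a deformation of our curve
carries the ambient variety $W$ along with it. Fantechi and Pardini
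\cite{FP} used this principle to study Hilbert schemes of curves.

\begin{theorem}
\label{sharp}
Let $n$ be as above, so that $r=49n^3$. For every sufficiently large $m$
prime to $7m_0$, the image $C=q(Y_m)$ is a rigid curve in $\PP^r$ with
$$
d=3nm^4,\qquad
g=\frac27\,(m^6-1)=\frac{2}{3\sqrt{3r}}\,d^{3/2}-\frac27 .
$$
\end{theorem}
{\bf Proof:}
Taking invariants is exact, so $C\cong Y_m/G$ is smooth and irreducible. We
have $\Theta\cdot Y=3$, and $[m]^*$ acts on $H^4(A,{\bf Z})$ as $m^4$. Hence
$7d=7n\Theta\cdot Y_m=21nm^4$. Since $m$ is prime to seven, $[m]$ permutes
$A^G$, and so $G$ has three fixed points on $Y_m$. The Hurwitz formula reads
$4m^6=7(2g-2)+18$. With (\ref{r}), this gives the stated values of $d$ and
$g$.

Choose a presentation on $\PP^r$
$$
\bigoplus\OO(-b_j)\longrightarrow\bigoplus\OO(-a_i)\longrightarrow\II_W
\longrightarrow0,\qquad a_i,\,b_j>0 .
$$
Apply lemma \ref{sections} and take invariants. For $m$ large, the map
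$H^0(\OO_W(k))\to H^0(\OO_C(k))$ is bijective when $k$ is $1$ or one of the
$a_i,b_j$. Thus $C$ is nondegenerate, and the presentation gives
\begin{equation}
\label{hom}
\Hom(\II_W,\OO_W)\cong\Hom(\II_W,\OO_C).
\end{equation}

\noindent{\bf 1)} We show that the action map
$$
\rho:\PGL_{r+1}\times\Hilb(W)\longrightarrow\Hilb(\PP^r)
$$
is smooth at $(1,[C])$, using the infinitesimal criterion. Let $R'\to R$ be
a surjection of local Artin ${\bf C}$-algebras with one-dimensional kernel
$(\epsilon)$. Let $C'$ be a deformation of $C$ in $\PP^r$ over $R'$, and
suppose that a preimage of $C'|_R$ under $\rho$ is given. Lift its first
coordinate to $\PGL_{r+1}(R')$ and translate $C'$ by the inverse. We may
then assume that this coordinate is the identity, so that
$C'|_R\subset W_R$.

The map $\II_W\otimes R'\to\OO_{C'}$ now has its image in
$\epsilon\,\OO_{C'}\cong\OO_C$. It defines an element of
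$\Hom(\II_W,\OO_C)$. By (\ref{hom}) and lemma \ref{threefold}, this element
is induced by a vector field $\xi$ on $\PP^r$. The projective transformation
whose action on functions is $1-\epsilon\xi$ is the identity over $R$, and
it moves $C'$ into $W_{R'}$. This gives the required lift.

\noindent{\bf 2)} We show that $[C]$ is isolated in $\Hilb(W)$. Let
${\cal C}\subset W\times B$ be a flat family over a smooth connected
one-dimensional base, with fiber $C$ over $0\in B$. After shrinking $B$ we
may assume that the family is smooth. The inverse image of $\cal C$ in
$A^\circ\times B$ is a smooth surface, finite and \'etale over
${\cal C}\cap(W^\circ\times B)$. Let $\cal Y$ be the normalization of its
closure in $A\times B$. Then $\cal Y$ is finite over $\cal C$, it is flat
and proper over $B$, and $G$ acts on it.

The fiber ${\cal Y}_0$ is a Cartier divisor on a normal surface, so it has
pure dimension one and no embedded points. Outside a finite set it equals
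$Y_m\cap A^\circ$. It is therefore integral, and it maps finitely and
birationally onto $Y_m$. Since $Y_m$ is smooth, ${\cal Y}_0\cong Y_m$. After
shrinking $B$ again, ${\cal Y}\to A\times B$ is a closed immersion. It
defines a map $B\to\Hilb(A)^G$ sending $0$ to $[Y_m]$. By lemma
\ref{isolated} this map is constant. As ${\cal C}_b=q({\cal Y}_b)$, the
family $\cal C$ is constant too.

By 2), the set $\PGL_{r+1}\times\{[C]\}$ is open in the source of $\rho$. By
1) and homogeneity, $\rho$ is smooth along this set. Its image is therefore
open, and this image is the orbit of $[C]$.
\qed

\section{Two Examples}

\noindent{\bf I) Curves in $\PP^4$}

Here the bound can be made explicit. Suppose that
$$
g\ \geq\ d^{3/2}+3d^{4/3}.
$$
This forces $d>5$. We saw in the proof of theorem \ref{main} that
$s_3<\sqrt d$, and lemma \ref{count} gives $s_4<3d^{1/3}$. Proposition
\ref{reduction}, applied to $f_3$, yields
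$$
\dim_{[C]}\Hilb(\PP^4)\ \geq\ g-1+(5-s_3-s_4)\,d\ >\ 5d-1\ >\ 24 .
$$
Hence $C$ is not rigid.

\medskip

\noindent{\bf II) Components of bounded dimension in $\PP^r$, $r\geq7$}

Theorem \ref{sharp} covers only special values of $r$. The curves $Y_m$
themselves show that the exponent in (\ref{bound}) is sharp for every
$r\geq7$. Choose $l\geq3$ with $l^3\geq r+1$. A general $r$-dimensional
subsystem of $|l\Theta|$ embeds $A$ in $\PP^r$. Let $m$ be large and prime
to $m_0$. By lemma \ref{sections} the curve $Y_m$ is nondegenerate, and the
argument for (\ref{hom}) gives
$$
H^0(N_{A/\PP^r}|_{Y_m})=H^0(N_{A/\PP^r}).
$$
The sequence of normal bundles and lemma \ref{isolated} now give
$$
h^0(N_{Y_m/\PP^r})\ \leq\ 4+h^0(N_{A/\PP^r}).
$$
The right side does not depend on $m$, while $d=3lm^4$ and $g=2m^6+1$. So
$\Hilb(\PP^r)$ has infinitely many components of bounded dimension whose
general members are nondegenerate curves with $g>2(3l)^{-3/2}\,d^{3/2}$.

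\begin{thebibliography}{KKL19}

\bibitem[Che09]{Chen}
D.~Chen.
\newblock On the dimension of the Hilbert scheme of curves.
\newblock {\em Math. Res. Lett.}, 16:941--954, 2009.
\newblock Statements are numbered as in arXiv:0808.3604.

\bibitem[CP99]{CP}
M.~Chardin and P.~Philippon.
\newblock R\'egularit\'e et interpolation.
\newblock {\em J. Algebraic Geom.}, 8:471--481, 1999.

\bibitem[ELS01]{ELS}
L.~Ein, R.~Lazarsfeld, and K.~E. Smith.
\newblock Uniform bounds and symbolic powers on smooth varieties.
\newblock {\em Invent. Math.}, 144:241--252, 2001.

\bibitem[FP96]{FP}
B.~Fantechi and R.~Pardini.
\newblock On the Hilbert scheme of curves in higher-dimensional projective
space.
\newblock {\em Manuscripta Math.}, 90:1--15, 1996.

\bibitem[GP78]{GP}
L.~Gruson and C.~Peskine.
\newblock Genre des courbes de l'espace projectif.
\newblock In {\em Algebraic Geometry (Troms{\o}, 1977)}, Lecture Notes in
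Math. 687, pages 31--59. Springer, 1978.

\bibitem[Hac04]{Hac}
C.~D. Hacon.
\newblock A derived category approach to generic vanishing.
\newblock {\em J. Reine Angew. Math.}, 575:173--187, 2004.

\bibitem[HM98]{HM}
J.~Harris and I.~Morrison.
\newblock {\em Moduli of Curves}.
\newblock Graduate Texts in Mathematics 187. Springer, 1998.

\bibitem[KKL19]{KKL}
C.~Keem, Y.-H. Kim, and A.~F. Lopez.
\newblock Irreducibility and components rigid in moduli of the Hilbert
scheme of smooth curves.
\newblock {\em Math. Z.}, 292:1207--1222, 2019.

\bibitem[Kol96]{Kol}
J.~Koll\'ar.
\newblock {\em Rational Curves on Algebraic Varieties}.
\newblock Springer, 1996.

\bibitem[Muk81]{Muk}
S.~Mukai.
\newblock Duality between $D(X)$ and $D(\hat X)$ with its application to
Picard sheaves.
\newblock {\em Nagoya Math. J.}, 81:153--175, 1981.

\bibitem[Ray83]{Ray}
M.~Raynaud.
\newblock Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de
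torsion.
\newblock In {\em Arithmetic and Geometry, Vol. I}, Progr. Math. 35, pages
327--352. Birkh\"auser, 1983.

\bibitem[Shi98]{Shi}
G.~Shimura.
\newblock {\em Abelian Varieties with Complex Multiplication and Modular
Functions}.
\newblock Princeton University Press, 1998.

\bibitem[Wal20]{Wal}
M.~N. Walsh.
\newblock The polynomial method over varieties.
\newblock {\em Invent. Math.}, 222:469--512, 2020.

\end{thebibliography}

\end{document}
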